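\documentclass{amsart}

\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{exe}[thm]{Example}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\N{\mathbb N}
\newcommand\DD{\mathbb D}
\newcommand\LL{\mathbb L}
\newcommand\XX{\mathcal X}
\newcommand\YY{\mathcal Y}
\newcommand\GG{\mathcal G}
\newcommand\OO{\mathcal O}
\newcommand\eps{\varepsilon}
\newcommand\Ainf{A_{\mathrm{inf}}}
\newcommand\Bin{B_{\mathrm{in}}}
\newcommand\Bout{B_{\mathrm{out}}}
\newcommand\Bd{B_{\partial}}
\newcommand\Be{B_{\mathrm e}}
\newcommand\Bst{B_{\mathrm{st}}}
\newcommand\BdR{B_{\mathrm{dR}}}
\newcommand\Dst{D_{\mathrm{st}}}
\DeclareMathOperator\GL{GL}
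\DeclareMathOperator\Mat{M}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Fil{Fil}

\title[Analytic variation and nilpotent orbits]{On the fibres of $p$-adic local systems and their nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F80, 14G22}
\keywords{$p$-adic representations, local systems, nilpotent orbits, Griffiths transversality, Wach modules}

\begin{document}

\maketitle

\selectlanguage{english}
\begin{abstract}
We show that the fibres of any $\Z_p$-local system on a smooth rigid space over a $p$-adic field form a locally analytic family of Galois representations, whose derivative satisfies a form of Griffiths transversality. Along a normal crossings divisor with unipotent monodromy, the family extends analytically to the boundary, where it becomes a nilpotent orbit. This analogue of Schmid's theorem needs no de Rham hypothesis. We also estimate the distance to the orbit, with a constant depending only on $p$ and the rank. When the limit is crystalline, the orbit consists of naive semi-stable representations.
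\end{abstract}

\selectlanguage{french}
\begin{abstract}
Les fibres d'un $\Z_p$-syst\`eme local quelconque sur un espace rigide lisse forment une famille localement analytique de repr\'esentations galoisiennes. Si la monodromie au bord est unipotente, cette famille s'y prolonge analytiquement par une orbite nilpotente.
\end{abstract}
\selectlanguage{english}

\tableofcontents

\section{Introduction}

\subsection{Notation}
Throughout, $p$ is any prime, $K$ is a finite extension of $\Q_p$ with absolute Galois group $G_K$, and $C$ is the completion of $\overline K$. The valuations of $C$ and of its tilt $C^\flat$ are written $v$, with $v(p)=1$. We choose $\eps=(1,\zeta_p,\dots)$ and $\varpi=(p,p^{1/p},\dots)$ in $C^\flat$, and write $\chi$ for the cyclotomic character. We put $\Be=B_{\mathrm{cris}}^{\varphi=1}$. For a $p$-adic representation $W$, the fundamental exact sequence
\[
0\to\Q_p\to\Fil^{-1}\Be\to C(-1)\to0
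\]
gives a connecting map $\delta:(W\otimes C(-1))^{G_K}\to H^1(G_K,W)$.

Let $\Omega$ be a free $\Z_p$-module of finite rank, and $\OO(\Omega)$ the Tate algebra over $\Q_p$ in its coordinates. An \emph{analytic family} on $\Omega$ is a continuous homomorphism $\rho:G_K\to\GL_d(\OO(\Omega))$ whose specializations $\rho_z$, $z\in\Omega$, take values in $\GL_d(\Z_p)$.

\subsection{Nilpotent orbits and naive representations}
There are two kinds of families in $p$-adic Hodge theory. Arithmetic families are representations of $G_K$ with coefficients in an affinoid algebra \cite{BC08,KL10}. Geometric families are \'etale local systems $\LL$ on a rigid space $S$, which give a representation $\LL_x$ of $G_K$ for every $x\in S(K)$. The two theories have been developed separately \cite[\S0.2]{KL15}, and they behave quite differently \cite{LZ17}. For a general $\LL$, one knows from Kisin \cite{Kis99} that $x\mapsto\LL_x$ is locally constant modulo each power of $p$.

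We regard $x\mapsto\LL_x$ as a period map. Over the complex numbers, period maps are holomorphic and horizontal \cite{Gri68}, and at the boundary they are governed by Schmid's nilpotent orbit theorem \cite{Sch73}. We prove the corresponding statements for arbitrary $p$-adic local systems. The first says that a geometric family is locally an arithmetic family.

\begin{thm}\label{A}
Let $\LL$ be a $\Z_p$-local system on a smooth rigid space $S$ of dimension $n$ over $K$, and let $s\in S(K)$. There are a chart $(p^m\OO_K)^n\subset S(K)$ centred at $s$ and an analytic family $\rho$ on it such that $\rho_x\simeq\LL_x$ for all $x$. The derivative of $\rho$ at $s$ factors as
\[
T_sS\xrightarrow{\ \vartheta\ }(\End\LL_s\otimes C(-1))^{G_K}\xrightarrow{\ \delta\ }H^1(G_K,\End\LL_s[1/p]),
\]
where $\vartheta$ is $K$-linear.
\end{thm}

The model for the boundary comes from the \emph{naive} semi-stable representations, those for which $N\Fil^i\subset\Fil^{i-1}$ \cite{Bre97}. Tavares Ribeiro \cite{TR12} attaches to such a representation a crystalline one, from which it differs only by the unipotent action of a generator $\tau$ of the Kummer tower (compare \cite{Ill94}). More generally, let $\Psi$ be a $\Z_p$-representation of $\Z_p(1)^r\rtimes G_K$ on which the generators $\tau_j$ of $\Z_p(1)^r$ are unipotent. Let $\widetilde K$ be the group of compatible systems $\tilde x$ of $p$-power roots of elements $x\in K^\times$, and $Q\simeq\Z_p^{[K:\Q_p]+2}$ its pro-$p$ completion. Each $\kappa\in Q$ has a Kummer cocycle $\xi_\kappa$. For $\kappa\in Q^r$, let $\Psi_\kappa$ be the module $\Psi$ on which $g\in G_K$ acts by
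\[
\tau_1^{\xi_{\kappa_1}(g)}\cdots\tau_r^{\xi_{\kappa_r}(g)}\,g .
\]
We call $(\Psi_\kappa)_\kappa$ a \emph{nilpotent orbit}. The image of $\tilde x$ in $Q$ plays the role of $\log x$.

Let $\DD$ be the closed unit polydisc over $K$ with coordinates $x_1,\dots,x_n$, and $\DD^*$ the complement of $x_1\cdots x_r=0$. A local system on $\DD^*$ with unipotent monodromy has a limit $\Psi$ at the origin (Definition \ref{unip}), hence a nilpotent orbit. For $x\in\DD^*(K)$, we write $\tilde x\in\widetilde K^r$ for any choice of roots of $x_1,\dots,x_r$. Our main result is the following.

\begin{thm}\label{B}
Let $\LL$ be a $\Z_p$-local system on $\DD^*$ with unipotent monodromy. For $m$ large, there is an analytic family $\rho$ on $(p^m\OO_K)^n\times Q^r$ such that:
\begin{enumerate}
\item $\rho_{0,\kappa}=\Psi_\kappa$ for all $\kappa\in Q^r$;
\item $\rho_{x,\tilde x}\simeq\LL_x$ for all $x\in\DD^*(K)\cap(p^m\OO_K)^n$;
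\item for the same $x$, there is a $G_K$-equivariant isomorphism $\LL_x\otimes\Be\simeq\Psi_{\tilde x}\otimes\Be$.
\end{enumerate}
\end{thm}

The integer $m$ that we obtain depends on $K$ and $\LL$. The distance to the orbit, however, can be bounded uniformly, and so at all algebraic points at once.

\begin{thm}\label{C}
There is a constant $c$, depending only on $p$ and $d$, with the following property. If $\LL$ has rank $d$ and unipotent monodromy, if $k\geq1$, and if $x\in\DD^*(K)$ satisfies $v(x_j)\geq k+c$ for all $j$, then $\LL_x/p^k\simeq\Psi_{\tilde x}/p^k$.
\end{thm}

The coefficient of $k$ is optimal. When $\Psi$ is crystalline, it follows that the nearby fibres are semi-stable and asymptotically naive. On a punctured disc, either all fibres close enough to the origin are naive or none is (Proposition \ref{dicho}).

The closest earlier results concern de Rham local systems. In the interior, their fibres are described by a period map to a flag variety \cite{LV20,Shi22,BS22}. Together with \cite{KL10,Hel16}, this gives another approach to Theorem \ref{A} in that case, after inverting $p$. Their behaviour at the boundary is studied in \cite{DLLZ23b,DY25,DMY26}, and \cite{RF16} considers nilpotent orbits on the side of filtered $(\varphi,N)$-modules. A general local system has no filtered module, and we work instead on the Fargues--Fontaine curve.

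The proof starts from a module over a ring of power series in variables $Y_j$, on which the $\tau_j$ are unipotent modulo $Y$. We call it a Wach module by analogy with \cite{TR12}; see \cite{AB26} for Wach modules of log-crystalline local systems. It is obtained by the Tate--Sen method, as in \cite{AB08,BC08}, and related constructions appear in \cite{LZ17,How25,CLWYZ26}. We show that it is isomorphic to the module of the nilpotent orbit, up to a pole of bounded order along $t=0$. The fibre at $x$ is given by $Y=[\tilde x]$, which is not an analytic function of $(x,\tilde x)\in K\times Q$ on the whole curve. It is one near $t=0$, and that is the only place where the fibre differs from the orbit.

\section{Fontaine's theory}

\subsection{Period rings}
We refer to \cite{FF18} and \cite[\S\S II.1--II.2]{FS21} for the facts recalled here. Rings of functions on affinoids carry their spectral norm $\|\cdot\|$, for which they are complete.

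\subsubsection{A fundamental annulus}
Put $\Ainf=W(\OO_{C^\flat})$, $\mu=[\eps]-1$ and $t=\log[\eps]$. Let $\YY$ be the adic space $\operatorname{Spa}\Ainf\setminus\{p[\varpi]=0\}$, and let $\YY_{[a,b]}$ be the affinoid $|p|^b\leq|[\varpi]|\leq|p|^a$. We fix
\[
a=\frac2{p+1},\qquad I=[a,pa],\qquad B=\OO(\YY_I).
\]
The ring $B$ is a domain, on which $G_K$ acts continuously by isometries. Since $1$ is the only power of $p$ in $I$, Fontaine's map $\theta:B\to C$ has kernel $tB$.

The curve $\XX=\YY/\varphi^\Z$ is obtained from $\YY_I$ by identifying the circles $\YY_{[a,a]}$ and $\YY_{[pa,pa]}$ through $\varphi$. We say that a function or section $b$ \emph{glues} if $\varphi$ carries its restriction to $\YY_{[pa,pa]}$ to its restriction to $\YY_{[a,a]}$. One has $H^0(\XX,\OO)=\Q_p$ and $H^1(\XX,\OO)=0$. The elements of $B[1/t]$ that glue form the ring $\Be$, and $\Fil^{-1}\Be=\Be\cap t^{-1}B$.

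\begin{lem}\label{div}
There is a constant $c_0\geq1$ such that:
\begin{enumerate}[(i)]
\item for $\alpha\in\Z[1/p]\setminus\Z$, the element $[\eps]^\alpha-1$ has an inverse in $B$ of norm at most $c_0$;
\item for every integer $i\geq1$, we have $it=([\eps]^i-1)b_i$ with $b_i\in B$ and $\|b_i\|\leq c_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The element $z=[\eps]^\alpha-1$ has norm $<1$, and $\alpha t=z\sum_{l\geq0}(-z)^l/(l+1)$. If $\alpha\in\Z$, then $\|z\|\leq\|\mu\|$, which gives (ii). If $\alpha\notin\Z$, then $z$ divides $t$ and $\theta(z)\neq0$, so $z$ is a unit. Up to a unit of $\Ainf$, it equals $[\eps^{1/p^k}]-1$ for some $k\geq1$. This is congruent modulo $p\Ainf$ to $[\eps^{1/p^k}-1]$, whose inverse has norm tending to $1$ as $k\to\infty$. This gives (i).
\end{proof}

We fix the rank $d$ and put $\ell=2d-1$.

\begin{lem}\label{op}
Let $T,T'\in\GL_d(\Z_p)$ be unipotent and $\lambda\in\Ainf$. There is an $\Ainf$-linear operator on $\Mat_d(\Ainf)$ whose composite with $M\mapsto\lambda TM-MT'$, in either order, is $(\lambda-1)^\ell$.
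\end{lem}

\begin{proof}
The operator $u(M)=TMT'^{-1}$ satisfies $(u-1)^\ell=0$. Up to right multiplication by $T'$, the given operator is $(\lambda-1)+\lambda(u-1)$, and we use a finite geometric series.
\end{proof}

\subsubsection{A neighbourhood of $t=0$}
Let $k$ be so large that $|t|>|p|^k$ on the two boundary circles of $\YY_I$. Let $\Bin$ and $\Bd$ be the rings of functions on the subsets $|t|\leq|p|^k$ and $|t|=|p|^k$ of $\YY_I$. Let $\Bout\supset\Be$ be the ring of functions on $|t|\geq|p|^k$ that glue. All three are stable under $G_K$, and $\Bin/t\Bin=C$. The Mayer--Vietoris sequence on $\XX$ is
\[
0\to\Q_p\to\Bin\oplus\Bout\to\Bd\to0 .
\]
Choose a closed complement $\Bout^0$ of $\Q_p$ in $\Bout$. By the open mapping theorem, $\Bd=\Bin\oplus\Bout^0$ topologically. Thus $\Bin$ and $\Bout$ are closed subrings of $\Bd$ with intersection $\Q_p$. Let $\pi$ be the projection onto $\Bout^0$. The next statement is a form of Cartan's lemma.

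\begin{lem}\label{cartan}
If $U\in\GL_d(\Bd)$ is close enough to $1$, there is a unique $F\in1+\Mat_d(\Bout^0)$ such that $H=U^{-1}F$ lies in $\Mat_d(\Bin)$. We have $F\in\GL_d(\Bout)$, $H\in\GL_d(\Bin)$, $\|F-1\|<1$, $\|H-1\|<1$, and
\[
F=1+\pi(U-1)+O(\|U-1\|^2).
\]
The same holds over $\OO(\Omega)\widehat\otimes\Bd$, compatibly with specialization.
\end{lem}

\begin{proof}
The condition on $F=1+F_0$ reads $F_0=-\pi\big((U^{-1}-1)(1+F_0)\big)$. The right side is a contraction in $F_0$. The estimates follow, and a matrix at distance $<1$ from $1$ over a closed subring is invertible over that subring.
\end{proof}

By uniqueness, $F$ depends only on the coset $U\cdot\GL_d(\Bin)$.

\subsection{Kummer towers}

\subsubsection{Kummer classes}
The group $\widetilde K\subset C^{\flat\times}$ is an extension of $K^\times$ by $\Z_p(1)$. It is the product of $\Z$, a finite group of order prime to $p$, and a free $\Z_p$-module of rank $[K:\Q_p]+1$. Define $\xi_{\tilde x}$ by $g(\tilde x)=\eps^{\xi_{\tilde x}(g)}\tilde x$. The map $\tilde x\mapsto\xi_{\tilde x}$ extends $\Z_p$-linearly to $Q$.

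\begin{lem}\label{teich}
For $k$ large, the following hold.
\begin{enumerate}[(i)]
\item The inclusion $K\subset C$ lifts to an embedding $K\subset\Bin^{G_K}$.
\item There is a $\Z_p$-linear map $z:Q\to\Bin$ such that $u(\kappa)=\exp(tz(\kappa))$ satisfies
\[
[\tilde x]=x\,u(\tilde x),\qquad g(u(\kappa))=[\eps]^{\xi_\kappa(g)}u(\kappa).
\]
\item There is $Z\geq1$ such that $\|z(\kappa)\|\leq Z$ for all $\kappa$, and $\|\mu\|,\|t\|\leq|p|^2/Z$, in $\Bin$.
\end{enumerate}
\end{lem}

\begin{proof}
When $k$ grows, the norm of a given element does not increase, and the norm of a given multiple of $t$ tends to $0$.

Let $P$ be the minimal polynomial over $\Q_p$ of an integral generator of $K$, and lift that generator to $y\in\Ainf$. Then $P(y)$ tends to $0$ in $\Bin$. By a B\'ezout relation, $P'(y)$ has an inverse of bounded norm. Hensel's lemma gives a unique root of $P$ near $y$. The elements $g(y)-y$ lie in the principal ideal $\ker\theta\subset\Ainf$, so they tend to $0$ uniformly in $g$. Hence the root is invariant, which proves (i).

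The continuous homomorphism $\tilde x\mapsto[\tilde x]/x$ takes values in $1+t\Bin$. As $\widetilde K$ is topologically finitely generated, we may increase $k$ so that its values are within $|p|^2$ of $1$. Its logarithm then extends to a $\Z_p$-linear map $Q\to t\Bin$. Dividing by $t$ on a basis of $Q$ defines $z$. The formula for $g(u(\kappa))$ holds on $\widetilde K$, hence on $Q$. Finally, choose a bound $Z$ for $z$ and increase $k$ once more.
\end{proof}

We fix such a $k$ for the definition of $\Bin$, $\Bout$ and $\Bd$, and from now on we measure their elements in $\Bd$. Note that $u$ is an element of norm $1$ of $\OO(Q)\widehat\otimes\Bin$.

\subsubsection{Unipotent local systems}
Let $\DD_\infty=\operatorname{Spa}C\langle x_1^{1/p^\infty},\dots,x_n^{1/p^\infty}\rangle$. The group $\GG=\Z_p(1)^n\rtimes G_K$ acts on it: $\tau_j$ multiplies $x_j^{1/p^i}$ by $\zeta_{p^i}$, and $G_K$ acts on the coefficients. We have $g\tau_jg^{-1}=\tau_j^{\chi(g)}$.

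\begin{dfn}\label{unip}
Let $\LL$ be a $\Z_p$-local system of rank $d$ on $\DD^*$. Suppose that each $\LL/p^i$ extends to an \'etale local system on the whole polydisc after extracting suitable $p$-power roots of $x_1,\dots,x_r$. These extensions are unique, so they define a $\GG$-equivariant local system $\LL_\infty$ on $\DD_\infty$. Its fibre $\Psi$ at the origin is the \emph{limit} of $\LL$. We say that $\LL$ has \emph{unipotent monodromy} if, in addition, the $\tau_j$ are unipotent on $\Psi$.
\end{dfn}

By the rigid Abhyankar lemma \cite{Lut93,DLLZ23a}, this is the usual condition on local monodromy. By Grothendieck's quasi-unipotence argument, every $\LL$ satisfies it after a finite Kummer cover. It is automatic for $r=0$.

We fix such an $\LL$ and a basis of $\Psi$. We write $\sigma:\GG\to\GL_d(\Z_p)$ for the action on $\Psi$, and $T_j=\sigma(\tau_j)$. Thus $T_j=1$ for $j>r$. For $\kappa\in Q^n$, put
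\[
s_\kappa(g)=\prod_j\tau_j^{\xi_{\kappa_j}(g)}\cdot g,\qquad\sigma_\kappa=\sigma\circ s_\kappa .
\]
Then $\sigma_\kappa$ is the representation $\Psi_\kappa$. It is polynomial in $\kappa$, of bounded degree, and depends only on $\kappa_1,\dots,\kappa_r$.

Let $x\in\DD^*(K)$. We complete $\tilde x$ by choosing roots of the remaining coordinates, and take the class in $Q$ to be $0$ when $x_j=0$. This gives a point of $\DD_\infty$ fixed by $s_{\tilde x}(G_K)$. The fibre of $\LL_\infty$ at this point, with this action, is $\LL_x$.

\section{Wach modules}

\subsection{The Wach module of a local system}
A $\Z_p$-local system on a perfectoid space defines a vector bundle on the relative Fargues--Fontaine curve, compatibly with base change. Over $\operatorname{Spa}C$, this is the functor $W\mapsto W\otimes\OO$ (\cite[\S8.5]{KL15}, \cite[\S II.2]{FS21}). We apply it to $\LL_\infty$.

Put $Y_j=[x_j^\flat]$. For an integer $e\geq0$, the part of the relative annulus over $\YY_I$ where all $|Y_j|\leq|p|^e$ has ring of functions
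\[
\widetilde A_e=\Big\{\sum_{\alpha\in\N[1/p]^n}b_\alpha Y^\alpha\ :\ b_\alpha\in B,\ \|b_\alpha\|p^{-e|\alpha|}\to0\Big\},
\]
where $|\alpha|=\sum\alpha_j$. We give it the norm $\sup\|b_\alpha\|p^{-e|\alpha|}$, and let $A_e$ be the subring of series with integer exponents. The group $\GG$ acts by isometries: $\tau_jY^\alpha=[\eps]^{\alpha_j}Y^\alpha$, and $G_K$ fixes $Y^\alpha$. We shall often use that a series without constant term has norm tending to $0$ as $e\to\infty$.

The bundle attached to $\LL_\infty$ gives a projective $\widetilde A_e$-module $M_e$ of rank $d$, with a continuous semilinear action of $\GG$. Its specialization at $Y=0$ is $\Psi\otimes B$. If $a\,v(x_j)\geq e$ for all $j$, its specialization at $Y=[\tilde x]$ is defined and equals $\LL_x\otimes B$.

\begin{prop}\label{wach}
For $e$ large, $M_e$ has a basis $w$ such that:
\begin{enumerate}[(i)]
\item at $Y=0$, it is the chosen basis of $\Psi$;
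\item for all $\gamma\in\GG$, we have $\gamma(w)=wP_\gamma$ with $P_\gamma\in\GL_d(A_e)$;
\item at $Y=[\tilde x]$, its matrix in a $\Z_p$-basis of $\LL_x$ has norm at most $1$, and so does the inverse matrix.
\end{enumerate}
\end{prop}

The $A_e$-span of $w$ is the Wach module of the introduction.

\begin{proof}
Lift the basis of $\Psi$ to $M_0$, and the dual basis to the dual of $M_0$. The matrix of pairings has constant term $1$, so it is invertible for $e$ large. We obtain a basis satisfying (i), and each $P_\gamma$ has constant term $\sigma(\gamma)$.

Fix $j$. Write a series, or a matrix of series, as $M=M'+M''$, where $M'$ collects the terms with $\alpha_j\in\Z$. Put $c_1=c_0^\ell$, and let $T,T'\in\GL_d(\Z_p)$ be unipotent. By Lemmas \ref{div} and \ref{op}, the operator $M\mapsto T\tau_j(M)-MT'$ is invertible on the matrices with $M'=0$, with inverse of norm at most $c_1$. This has the following consequence.

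\smallskip
$(*)$ \emph{If $P''=R''=0$, if $\|P-T\|$ and $\|R-T'\|$ are less than $1/c_1$, and if $P\tau_j(M)=MR$, then $M''=0$.}
\smallskip

Indeed $M''$ satisfies the same equation, so that
\[
T\tau_j(M'')-M''T'=(T-P)\tau_j(M'')+M''(R-T').
\]
If $M''\neq0$, this gives $\|M''\|<\|M''\|$.

Suppose now that the matrices $P_{\tau_1},\dots,P_{\tau_n}$ have integer exponents in $Y_1,\dots,Y_{j-1}$. Put $P=P_{\tau_j}$, and increase $e$ so that $\eta=\|P-T_j\|<1/c_1$. Solve $T_j\tau_j(M)-MT_j=-P''$ with $M'=0$ and $\|M\|\leq c_1\|P''\|<1$. Then
\[
P(1+\tau_jM)-(1+M)P'=(P-T_j)\tau_j(M)-M(P'-T_j).
\]
In the basis $w(1+M)$, the matrix of $\tau_j$ is therefore within $c_1\eta\|P''\|$ of $P'$. We iterate. In the limit $P''=0$, and neither (i) nor the condition on $Y_1,\dots,Y_{j-1}$ has been affected. Applying $(*)$ to the relation $P_{\tau_j}\tau_j(P_{\tau_i})=P_{\tau_i}\tau_i(P_{\tau_j})$ gives $P_{\tau_i}''=0$ for all $i$. After $n$ steps, all the $P_{\tau_j}$ lie in $\GL_d(A_e)$.

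Increase $e$ so that $\|P_{\tau_j}-T_j\|<1/c_1$ for all $j$. For $b\in\N$, the matrix $P_{\tau_j^b}$ lies in $\GL_d(A_e)$ and is within $\|P_{\tau_j}-T_j\|$ of $T_j^b$. By continuity this holds for $b\in\Z_p$. For $g\in G_K$ and $b=\chi(g)^{-1}$, we have
\[
P_{\tau_j}\tau_j(P_g)=P_g\,g(P_{\tau_j^b}),
\]
and $(*)$ shows that $P_g$ has integer exponents. This proves (ii).

For (iii), pass to the affinoid perfectoid cover of $\DD_\infty$ that parametrizes $\Z_p$-bases of $\LL_\infty$. Let $E$ be the matrix of $w$ in the tautological basis. The locus where the entries of $E^{\pm1}$ have absolute value at most $1$ is a rational subset, and by (i) it contains $\{Y=0\}$. This last set is the intersection of the rational subsets $\{|Y_j|\leq|p|^{e'}\text{ for all }j\}$. By compactness of the constructible topology, one of them lies in the locus.
\end{proof}

\subsection{Comparison with the nilpotent orbit}
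Let $h\geq0$ be the largest integer such that $(\End\Psi\otimes C(-h))^{G_K}\neq0$. It exists because the sum of the $K$-dimensions of these spaces, over all integers, is at most $d^2$.

\begin{prop}\label{U}
There is a matrix $U\in\GL_d(B[1/t][[Y]])$ with constant term $1$ such that
\begin{equation}\label{equiv}
\sigma(\gamma)\,\gamma(U)=UP_\gamma\qquad(\gamma\in\GG).
\end{equation}
For $e$ large, $t^hU$ and $t^hU^{-1}$ lie in $\Mat_d(A_e)$.
\end{prop}

\begin{proof}
Put $\tau=\tau_1\cdots\tau_n$, $T=\sigma(\tau)$ and $P=P_\tau$. In terms of homogeneous components, equation \eqref{equiv} for $\tau$ reads
\begin{equation}\label{rec}
[\eps]^i\,TU_i-U_iT=\sum_{l<i}U_lP_{i-l}.
\end{equation}
By Lemmas \ref{div} and \ref{op}, it has a unique solution over $B[1/t]$ with $U_0=1$.

If $U$ satisfies \eqref{equiv} for an element $\gamma'$, then $\sigma(\gamma)\gamma(U)P_\gamma^{-1}$ satisfies it for $\gamma\gamma'\gamma^{-1}$ and has constant term $1$. Taking $\gamma'=\tau$, uniqueness gives \eqref{equiv} for $\gamma\in\Z_p(1)^n$. Taking then $\gamma'=\tau^{1/\chi(g)}$ gives it for $\gamma=g\in G_K$.

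Suppose that a coefficient $U_\alpha$ has a pole of order $h'>h$ along $t=0$, and take $|\alpha|$ minimal. By \eqref{equiv},
\[
\sigma(g)g(U_\alpha)\equiv U_\alpha\sigma(g)\pmod{t^{-h}\Mat_d(B)}\qquad(g\in G_K).
\]
The leading term of $U_\alpha$ is thus a nonzero invariant of $\End\Psi\otimes C(-h')$, a contradiction. So $t^hU$ has coefficients in $B$.

It remains to prove convergence. We may assume $\|P\|\leq1$. Since $tB$ is closed, $\|b\|/\|tb\|$ is bounded on $B\setminus\{0\}$. Hence \eqref{rec}, Lemma \ref{op} and Lemma \ref{div}(ii) give a constant $c_2\geq1$ such that
\[
\|t^hU_i\|\leq c_2\,|i|^{-\ell}\max_{l<i}\|t^hU_l\|,
\]
where $|i|$ is the $p$-adic absolute value. As $|i!|^{-1}\leq p^i$, the norms $\|t^hU_i\|$ grow at most geometrically. Increasing $e$ by $1$ divides $\|t^hU_i\|$ by $p^i$, so $t^hU$ converges for $e$ large.

The same two arguments apply to $U^{-1}$, which satisfies $P_\gamma\,\gamma(U^{-1})=U^{-1}\sigma(\gamma)$.
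\end{proof}

We put $f=wU^{-1}$. It is a basis of $M_e[1/t]$, and $\gamma(f)=f\sigma(\gamma)$ by \eqref{equiv}. We write $w_x$ and $f_x$ for the specializations of $w$ and $f$ at $Y=[\tilde x]$.

\begin{prop}\label{Be}
If $a\,v(x_j)\geq e$ for all $j$, then $f_x$ is a basis of $\LL_x\otimes\Be$ on which $G_K$ acts through $\sigma_{\tilde x}$.
\end{prop}

\begin{proof}
Since $\varphi(Y_j)=Y_j^p$, Frobenius carries sections over $\YY_{[pa,pa]}$ defined for $|Y_j|\leq|p|^{pe}$ to sections over $\YY_{[a,a]}$ defined for $|Y_j|\leq|p|^e$. The function $t$ is invertible on these circles. Over $\YY_{[a,a]}$ we can therefore write $\varphi(f)=fM$, where $M=\sum M_\alpha Y^\alpha$ has constant term $1$. As $\varphi$ commutes with $\tau$, we have $[\eps]^{|\alpha|}TM_\alpha=M_\alpha T$. For $\alpha\neq0$, the element $[\eps]^{|\alpha|}-1$ is invertible on the circle, so $M_\alpha=0$ by Lemma \ref{op}. Thus $\varphi(f)=f$.

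Specialization at $[\tilde x]$ commutes with $\varphi$. So the matrix of $f_x$ in a basis of $\LL_x$ lies in $\GL_d(B[1/t])$ and glues, which means that it lies in $\GL_d(\Be)$. The group $G_K$ acts through $s_{\tilde x}$.
\end{proof}

The next lemma removes the dependence on Kummer classes in the directions where there is no boundary.

\begin{lem}\label{indep}
Let $e$ be large, $j>r$ and $\kappa\in Q$. Replacing $Y_j$ by $u(\kappa)Y_j$ multiplies $U$ on the right by an element of $\GL_d(\Bin\langle Y/p^e\rangle)$.
\end{lem}

\begin{proof}
Take $e$ such that $\|P_{\tau_j}-1\|\leq|p|^2/Z$, with $Z$ as in Lemma \ref{teich}, and put $z=z(\kappa)$. We have $\|\binom zl\|\leq(pZ)^l$, and $\tau_j-1$ has norm at most $|p|^2/Z$ on $\Bd\langle Y/p^e\rangle$. Since $\sum_l\binom zl([\eps]^i-1)^l=u(\kappa)^i$, the substitution is the operator $\sum_l\binom zl(\tau_j-1)^l$.

As $T_j=1$, we have $\tau_j(U)=UP_{\tau_j}$. Hence $(\tau_j-1)^lU=UC_l$, where $C_0=1$ and $C_{l+1}=P_{\tau_j}\tau_j(C_l)-C_l$. The $C_l$ have coefficients in $\Bin$ and norm at most $(|p|^2/Z)^l$. So $\sum_l\binom zlC_l$ converges to a matrix at distance $<1$ from $1$.
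\end{proof}

\subsection{The analytic family}
Fix $e$ large enough for all the preceding statements, and let $m\geq e/a$ and $m\geq e$. Put $\Omega=(p^m\OO_K)^n\times Q^r$. For $(x,\kappa)\in\Omega$, set $\kappa_j=0$ for $j>r$, and define
\[
y_j=x_j\,u(\kappa_j)\in\Bin .
\]
These are elements of $\OO(\Omega)\widehat\otimes\Bin$ of norm at most $|p|^m$. So $U(y)$ is a matrix over $\OO(\Omega)\widehat\otimes\Bd$, which tends to $1$ as $m\to\infty$. For $m$ large, Lemma \ref{cartan} gives a factorization $F=U(y)H$. Theorem \ref{B} follows from Proposition \ref{Be} and the next statement.

\begin{thm}\label{main}
The formula
\[
\rho_{x,\kappa}(g)=F^{-1}\,\sigma_\kappa(g)\,g(F)
\]
defines an analytic family on $\Omega$. We have $\rho_{0,\kappa}=\sigma_\kappa$, and $\rho_{x,\tilde x}\simeq\LL_x$ whenever $x\in\DD^*(K)\cap(p^m\OO_K)^n$.
\end{thm}

\begin{proof}
The formula defines a continuous map $G_K\to\GL_d(\OO(\Omega)\widehat\otimes\Bout)$. Fix a point $(x,\kappa)\in\Omega$. By Lemma \ref{teich}, $g(y_j)=[\eps]^{\xi_{\kappa_j}(g)}y_j$. So evaluation at $y$ turns the action of $s_\kappa(g)$ into that of $g$, and \eqref{equiv} gives
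\[
\sigma_\kappa(g)\,g(U(y))=U(y)\,P_{s_\kappa(g)}(y).
\]
Therefore $\rho_{x,\kappa}(g)=H^{-1}P_{s_\kappa(g)}(y)\,g(H)$ has coefficients in $\Bin\cap\Bout=\Q_p$. They lie in $\Z_p$ because $\|F-1\|<1$. A convergent power series with coefficients in $\Bout$, whose values on $\Omega$ lie in $\Q_p$, has its coefficients in $\Q_p$. Hence $\rho(g)\in\GL_d(\OO(\Omega))$. The map $\rho$ is a cocycle with invariant values, so it is a homomorphism. At $x=0$ we have $U(y)=1$ and $F=1$.

Now let $x\in\DD^*(K)$ and $\kappa=\tilde x$. Then $y_j=[\tilde x_j]$ for $j\leq r$, and $[\tilde x_j]=u(\tilde x_j)y_j$ for $j>r$. By Lemma \ref{indep}, the matrices $U([\tilde x])$ and $U(y)$ have the same coset modulo $\GL_d(\Bin)$. They therefore have the same factor $F$, say $F=U([\tilde x])H'$ with $\|H'-1\|<1$. Then
\[
f_xF=w_xH' .
\]
The left side is a basis of $\LL_x\otimes\Bout$ by Proposition \ref{Be}, and the right side is a basis of $\LL_x\otimes\Bin$. So this is a basis of $\LL_x[1/p]$, and by Proposition \ref{wach}(iii) it is a $\Z_p$-basis of $\LL_x$. Finally, $g(f_xF)=f_x\sigma_{\tilde x}(g)g(F)=f_xF\rho_{x,\tilde x}(g)$.
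\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The point $s$ has a neighbourhood isomorphic to $\DD$, and we apply Theorem \ref{main} with $r=0$ and $\Psi=\LL_s$. It remains to compute the derivative.

Let $U^{(j)}$ be the coefficient of $Y_j$ in $U$. Since $\tau_j(U)=UP_{\tau_j}$, the matrix $\mu U^{(j)}$ is the coefficient of $Y_j$ in $P_{\tau_j}$. So $U^{(j)}$ has at most a simple pole. Its polar part $\vartheta_j\in\End\Psi\otimes C(-1)$ is $G_K$-invariant by \eqref{equiv}. Put $\vartheta(x)=\sum x_j\vartheta_j$.

By Lemma \ref{cartan}, $F=1+b+O(|x|^2)$ with $b=\pi(\sum x_jU^{(j)})$. If $b_1\in\End\Psi\otimes\Fil^{-1}\Be$ lifts $\vartheta(x)$, then $\sum x_jU^{(j)}-b_1$ has coefficients in $\Bin$. So $b=\pi(b_1)$ differs from $b_1$ by a constant matrix, and $b$ is again a lift of $\vartheta(x)$. Now
\[
\rho_x(g)\sigma(g)^{-1}=1+\big(\sigma(g)g(b)\sigma(g)^{-1}-b\big)+O(|x|^2),
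\]
and the cocycle in parentheses represents $\delta(\vartheta(x))$.
\end{proof}

\begin{rmq}
The operator $\vartheta_j$ is read from the action of $\tau_j$ on the Wach module modulo $t$. This is the usual construction of the Higgs field of $\LL$, as in \cite{LZ17}.
\end{rmq}

\subsection{A uniform estimate}
For $s\in\Q_{\geq0}$, let $D(s)$ be the perfectoid disc $v(x)\geq s$ over $C$, in one variable, with its automorphism $\tau$. We put $\nu=4\ell$.

\begin{lem}\label{window}
Let $\beta\in H^1(D(s),\Z/p^\nu)$ be killed by $(\tau-1)^\ell$. Suppose that $\beta\bmod p^j$ vanishes on $D(s+j)$ for $1\leq j<\nu$. Then $\beta$ vanishes on $D(s+\nu)$.
\end{lem}

\begin{proof}
After rescaling, $s=0$. Let $R$ be the ring of functions on the tilt of $D(0)$, and $\mathfrak m$ the maximal ideal of $\OO_{C^\flat}$. By tilting and Artin--Schreier--Witt theory, $H^1(D(0),\Z/p^\nu)=W_\nu(R)/(\varphi-1)$. The elements of $W_\nu(R)$ are the series $\sum b_\alpha Y^\alpha$ with $b_\alpha\in W_\nu(C^\flat)$ tending to $0$. The map $\varphi-1$ is surjective on constants, and on series with coefficients in $W_\nu(\mathfrak m)$. It follows that
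\[
H^1(D(0),\Z/p^\nu)\simeq\bigoplus_{i\geq1,\ p\nmid i}W_\nu(C^\flat)/W_\nu(\mathfrak m),
\]
where the $i$-th component of a series is $\sum_{l\in\Z}\varphi^{-l}(b_{ip^l})$. On this component $\tau$ acts by $[\eps]^i$, and restriction to $D(j)$ is multiplication by $[\varpi]^{ij}$. So $\beta$ is given by elements $\beta_i\in\mu^{-\ell}W_\nu(\mathfrak m)$, and we must show that $[\varpi]^{i\nu}\beta_i\in W_\nu(\mathfrak m)$.

For $b=\sum_{j<\nu}p^j[b^{(j)}]$, put $v_j(b)=v(b^{(j)})$. The conditions $v_j\geq-j$ define a subring $\Lambda$ of $W_\nu(C^\flat)$. For any real $\lambda$, the conditions $v_j>\lambda-j$ define a $\Lambda$-module. Put $\mu_1=\varphi^{-1}(\mu)$. As $\mu/\mu_1$ generates $\ker\theta$, we have
\begin{equation}\label{mu}
\mu\in\Ainf^\times\cdot[\varpi]\,(1-p/[\varpi])\,\mu_1 .
\end{equation}
Moreover $\mu_1\equiv[\eps^{1/p}-1]$ modulo $p\Ainf$, and $v(\eps^{1/p}-1)=1/(p-1)\leq1$. Hence $\mu\in[\eps-1]\Lambda^\times$, and so $\mu_1\in[\eps^{1/p}-1]\varphi^{-1}(\Lambda)^\times$.

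The first of these inclusions gives $v_j(\beta_i)>-\ell p/(p-1)-j>-2\nu$. This settles the case $i\geq2$.

For $i=1$, the hypothesis gives $v_j(\beta_1)>-1-j$ for $j\leq\nu-2$. Write $\beta_1=\beta'+p^{\nu-1}[z]$, where $\beta'$ is the sum of the first $\nu-1$ terms. We must prove $v(z)>-\nu$. Put $b=(1-p/[\varpi])^\ell\beta_1$ and $b'=(1-p/[\varpi])^\ell\beta'$. Then $b=b'+p^{\nu-1}[z]$, and $v_{\nu-1}(b')>-\nu$ because $1-p/[\varpi]\in\Lambda$. By \eqref{mu}, $b$ lies in $[\varpi]^{-\ell}\mu_1^{-\ell}W_\nu(\mathfrak m)$, so that
\[
v_{\nu-1}(b)>-\ell-\frac\ell{p-1}-\frac{\nu-1}p\geq-\nu .
\]
Since $z=b^{(\nu-1)}-b'^{(\nu-1)}$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume $x\neq0$. Choose $j_0$ with $v(x_{j_0})$ minimal. The roots $\tilde x_j/\tilde x_{j_0}$ define a map $D(0)\to\DD_\infty$ above the line through $0$ and $x$. It is equivariant for $\tau=\tau_1\cdots\tau_n$ and for $s_{\tilde x}(G_K)$, and the latter group fixes both $0$ and $\tilde x$. It is therefore enough to prove that $\LL_\infty/p^k$ is constant on $D(k+c)$, for its global sections then identify the two fibres equivariantly.

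We use the $p$-adic Riemann existence theorem (\cite[\S2]{Lut93}, \cite[\S2.4]{Ram05}): a finite \'etale cover of the punctured unit disc over $C$ is a disjoint union of Kummer covers over a smaller punctured disc, whose radius depends only on $p$ and the degree. Apply it to the torsor of bases of $\LL/p^{2\nu}$ on our line. As the monodromy is unipotent, these Kummer covers have $p$-power degree. We obtain $c=c(p,d)$ such that $\LL_\infty/p^{2\nu}$ is constant on $D(c)$. This proves the claim for $k\leq2\nu$.

Let $k>2\nu$, assume the claim for smaller values, and put $k'=k-\nu$. On $D(k'+c)$, with the origin as base point, the monodromy of $\LL_\infty/p^k$ has the form $1+p^{k'}\beta$. Since $k'\geq\nu$, the map $\beta$ is a homomorphism, that is,
\[
\beta\in H^1(D(k'+c),\Z/p^\nu)\otimes\End\Psi .
\]
This class is $\tau$-invariant, and $(\tau-1)^\ell$ kills $\End\Psi$. So $(\tau-1)^\ell$ kills the coordinates of $\beta$. By induction they satisfy the hypothesis of Lemma \ref{window}, and therefore they vanish on $D(k+c)$.
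\end{proof}

\begin{rmq}
Take $K=\Q_p$, and let $\LL$ be the extension of $\Z_p$ by $\Z_p(1)$ on the disc with Kummer class $1-px$. Then $\LL_x/p^k\simeq\LL_0/p^k$ only if $1-px$ is a $p^k$-th power, which forces $v(x)\geq k$. So the coefficient of $k$ in Theorem \ref{C} cannot be lowered.
\end{rmq}

\section{Applications}

Theorem \ref{A} allows results on arithmetic families to be applied to the fibres of any local system. We begin with the loci where extra Galois invariants appear, which are the analogues of Hodge loci.

\begin{cor}
Let $\LL$ be a $\Z_p$-local system on a smooth rigid space $S$ over $K$, let $W$ be a $p$-adic representation of $G_K$, and let $i\geq0$. The set of $x\in S(K)$ such that $\dim\Hom_{G_K}(W,\LL_x[1/p])\geq i$ is locally the zero set of finitely many $\Q_p$-analytic functions. In particular, it is the union of an open set and a set of measure zero. The latter can be taken discrete if $S$ is a curve over $\Q_p$.
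\end{cor}

\begin{proof}
In a chart, the equivariant maps are the solutions of a linear system with coefficients in the noetherian ring $\OO(\Omega)$. The locus is defined by minors of this system.
\end{proof}

The kernel of $\delta$ in Theorem \ref{A} is a quotient of $(\End\LL_s\otimes\Be)^{G_K}$, which has dimension at most $d^2$ over $\Q_p$. This gives an infinitesimal Torelli theorem.

\begin{cor}
The derivative of $x\mapsto\LL_x$ at $s$ has rank at least $[K:\Q_p]\operatorname{rk}_K(\vartheta)-d^2$.
\end{cor}

We return to semi-stable representations. Put $N_j=\log T_j$, and normalize the monodromy of $\Bst$ by $N(\log[\tilde x])=-v(x)$. For de Rham local systems, statements of the following kind are found in \cite{DLLZ23b,Shi22,DY25}. Here nothing is assumed about $\LL$ beyond unipotence.

\begin{cor}\label{sst}
Let $\LL$ and $x$ be as in Theorem \ref{B}(2). Then $\LL_x[1/p]$ is semi-stable (resp.\ de Rham) if and only if $\Psi[1/p]$ is. There is an isomorphism of $\varphi$-modules $\Dst(\LL_x)\simeq\Dst(\Psi)$, under which the monodromy of $\Dst(\LL_x)$ becomes
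\[
N+t^{-1}\sum_{j\leq r}v(x_j)N_j .
\]
If $\Psi$ is crystalline, then $\Psi_{\tilde x}$ is naive and has the same $(\varphi,N)$-module as $\LL_x$.
\end{cor}

\begin{proof}
Since $\Be\subset\Bst^{\varphi=1,N=0}$, Theorem \ref{B}(3) allows us to replace $\LL_x$ by $\Psi_{\tilde x}$. Put $E=\exp(-t^{-1}\sum_{j\leq r}\log[\tilde x_j]N_j)$. We have
\[
\sigma(g)N_j\sigma(g)^{-1}=\chi(g)N_j,\qquad g(\log[\tilde x_j])=\log[\tilde x_j]+\xi_{\tilde x_j}(g)t,
\]
and therefore $\sigma_{\tilde x}(g)g(E)=E\sigma(g)$. So $E$ is an isomorphism $\Psi\otimes\Bst\to\Psi_{\tilde x}\otimes\Bst$ that commutes with $G_K$ and $\varphi$. Differentiating $E$ gives the formula for the monodromy. If $\Psi$ is crystalline, the monodromy of $\Dst(\Psi_{\tilde x})$ is $t^{-1}$ times an endomorphism of $\Psi[1/p]$, so it lowers the filtration by at most one step.
\end{proof}

When $\Psi$ is crystalline, Theorem \ref{C} shows moreover that $\LL_x/p^k$ is the reduction of a lattice in a naive representation as soon as all $v(x_j)\geq k+c$. As for $\LL_x$ itself, there are only two possibilities.

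\begin{prop}\label{dicho}
Suppose that $n=r=1$ and that $\Psi$ is crystalline. Either $\LL_x[1/p]$ is naive for all $x\in K^\times$ close enough to $0$, or it is naive for no such $x$.
\end{prop}

\begin{proof}
By Corollary \ref{sst}, the monodromy of $\Dst(\LL_x)$ is induced by the operator with matrix $v(x)t^{-1}N_1$ in the basis $f_x$. It lowers the filtration by at most one step if and only if $N_1$ preserves the lattice
\[
\Fil^0(\Dst(\LL_x)\otimes\BdR)=\LL_x\otimes\BdR^+ .
\]
This lattice has basis $w_x$. So $\LL_x[1/p]$ is naive if and only if $M=U^{-1}N_1U$ has no pole at $Y=[\tilde x]$.

We have $M\in t^{-2h}\Mat_d(A_e)$. If $M$ has no pole, we are in the first case. Otherwise its leading term is a nonzero matrix over $A_e/tA_e=C\langle Y/p^e\rangle$. This matrix does not vanish at $\theta([\tilde x])=x$ for $x\neq0$ small enough.
\end{proof}

The first case occurs when the Hodge--Tate weights lie in $\{0,1\}$. The second occurs already for the dilogarithm; note that the radius of the disc plays no role in Theorem \ref{B} or its consequences.

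\begin{exe}
Let $\LL$ be the dilogarithm local system on $\mathbb P^1\setminus\{0,1,\infty\}$ \cite{Del89}. Its graded pieces are $\Q_p(2)$, $\Q_p(1)$ and $\Q_p$, and its limit at $0$ is their direct sum. Up to sign, the two successive extension classes are the Kummer classes of $x$ and $1-x$.

Let $x\neq0$ be small, and suppose that $W=\LL_x[1/p]$ is naive. Its monodromy is then a morphism of filtered modules $\Dst(W)\to\Dst(W(-1))$, so it comes from a Galois map $W\to W(-1)$. This induces a morphism from the Kummer extension of $1-x$ to that of $x$. It is $\pm v(x)\neq0$ on the subobjects $\Q_p(1)$, and $\pm v(1-x)=0$ on the quotients $\Q_p$. So the class of $1-x$ in $H^1(G_K,\Q_p(1))$ is zero, which is false.

The representation $W$ is ordinary. Thus ordinary representations of dimension $3$ need not be naive, contrary to a statement in \cite{TR12}.
\end{exe}

\end{document}
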